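# Sharp non-uniqueness for the unforced SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0\le\alpha\le1$ we construct a compactly supported datum from which the unforced $\alpha$-SQG equation has a continuum of solutions, all continuous in time with values in every $W^{s,p}$ with $s<\alpha+2/p$. This proves the conjecture of Castro, Faraco, Mengual and Solera on the uniqueness threshold. For SQG itself, the solutions lie in $C^\gamma$ for all $\gamma<1$ and in $H^s$ for all $s<2$, and they are smooth in space away from one moving point.

## 1. Introduction

For $0\le\alpha\le1$ consider, on $\mathbb R^2$,

$$\partial_t\theta+\operatorname{div}(u\theta)=0,\qquad u=K*\theta,\qquad K(x)=\frac{x^\perp}{|x|^{2+\alpha}}. \tag{1.1}$$

Up to a constant rescaling of time, this is the 2D Euler equation for $\alpha=0$ and the surface quasi-geostrophic (SQG) equation for $\alpha=1$.

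Castro, Faraco, Mengual and Solera [CFMS] conjectured that the threshold for uniqueness in $W^{s,p}$ is $s=\alpha+2/p$. Extending work of Vishik [V], they proved non-uniqueness below this threshold with an external force. They left the unforced case open.

**Previous results without force.**

- For SQG, convex integration, initiated in [BSV], reaches $\Lambda^{-1}\theta\in C^{1-}$, where $\Lambda=(-\Delta)^{1/2}$ [DGR, IL]. See [Z] for general $\alpha$. In these classes $\theta$ has negative regularity.
- The best result I know with an integrable SQG scalar is that of Bruè, Jin and Nguyen [BJN]: non-uniqueness in $C_tL^p(\mathbb T^2)$ for $p=\frac43+10^{-5}$. This does not reach Resnick's class $L^\infty_tL^2$ [R].
- For Euler, non-uniqueness with vorticity in $L^p$, for every finite $p$, was obtained in recent preprints of Choi [Ch], Coiculescu [Co], and Hou, Qin, Song and Zhang [HQSZ]; see also [PS]. Those theorems concern $\alpha=s=0$.

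**Theorem 1.** Let $0\le\alpha\le1$. There are $T>0$, a compactly supported $\theta^\circ$ of mean zero, and a continuum of distinct weak solutions of (1.1) on $[0,T]$ with datum $\theta^\circ$. Each has the following properties.

1. It is supported in a fixed ball, and $\theta\in C([0,T];W^{s,p})$ for all $1\le p\le\infty$ and $0\le s<\alpha+2/p$.
2. For some $C$ and all $|x-y|\le\frac12$,
$$|u(t,x)-u(t,y)|\le C|x-y|\,\big|\log|x-y|\big|^C.$$
If $\alpha=1$, the same bound holds for $\theta$.
3. Off the graph of one Lipschitz curve $t\mapsto z_\infty(t)$, it is a classical solution and is $C^\infty$ in space.
4. It is renormalized, is equimeasurable with $\theta^\circ$, and conserves the Hamiltonian.

**Theorem 2.** Let $\theta_*\in C_c^\infty(\mathbb R^2)$ and $0\le s<\alpha+2/p$. If the mean-zero condition is dropped, $\theta^\circ$ can be taken arbitrarily close to $\theta_*$ in $W^{s,p}$.

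For SQG, uniqueness thus fails in $C_tC^\gamma$ for all $\gamma<1$, in $C_tH^s$ for all $s<2$, and in $C_tW^{1,p}$ for all $p<\infty$. Continuing the solutions past $T$ by [R] shows that global $L^2$ weak solutions are not unique.

The range in Theorem 1 is sharp, by the classical energy argument. If $s>\alpha+2/p$, a compactly supported solution in $L^\infty_tW^{s,p}$ has Lipschitz velocity. For two such solutions, $\psi=\Lambda^{\alpha-2}(\theta-\theta')$ satisfies
$$\tfrac{d}{dt}\|\psi\|^2_{\dot H^{1-\alpha/2}}=-2\langle\Lambda^{2-\alpha}\psi,u\cdot\nabla\psi\rangle\lesssim\|\nabla u\|_\infty\|\psi\|^2_{\dot H^{1-\alpha/2}}.$$
So the threshold is $\alpha+2/p$, as conjectured. We make no claim on the critical line itself.

**The mechanism.** The datum is an infinite sequence of ever smaller vortex dipoles. Dipole $n$ passes dipole $n+1$ near a time $t_n$, where $t_n\downarrow0$, and is slightly deflected. During its subsequent flight, this deflection changes the impact parameter of its encounter with dipole $n-1$ by a large amount. Information therefore arrives from $n=\infty$ in finite time.

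The main difficulty is that no global regularity theory is available for $\alpha>0$. We must keep infinitely many interacting cores smooth for an unbounded number of turnovers. Proposition 3 shows that if the field acting on a core has eight slow time derivatives, then so does the field the core generates. No derivative is lost, so this estimate closes for the coupled system.

**Credit.** Truncating a cascade, selecting a parameter by nested intervals, and passing to the limit is also the scheme of [HQSZ]; [Ch] likewise uses truncated cascades. Those papers use unstable quadrupoles of Euler patches. Amplification by scattering is modelled on Lanford's examples for infinitely many hard spheres. Section 2 draws on Arnold's energy method (see [GS]), on expansions for concentrated Euler and Navier–Stokes vortices [DDMW, G], and on Kreiss's bounded derivative principle [K]. Section 3 is a version of Darwin's drift [D].

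**Notation.** We write $x^\perp=(-x_2,x_1)$, $\{f,h\}=\nabla^\perp f\cdot\nabla h$ and $\partial_\phi=x^\perp\cdot\nabla$. The $L^2$ pairing and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We have $K=\nabla^\perp g$, where $g=-|x|^{-\alpha}/\alpha$ for $\alpha>0$ and $g=\log|x|$ for $\alpha=0$. The form $\langle f,\{h,k\}\rangle$ is invariant under cyclic permutations. Since $K$ is odd,

$$\langle f,K*f\rangle=0. \tag{1.2}$$

## 2. One vortex in a slowly varying field

Let $\Theta=c\exp(-1/(1-|x|^2))$ in $B_1$ and $\Theta=0$ outside, with $\int\Theta=1$. Put $\psi=g*\Theta$. Define smooth radial functions $\omega,\Omega$ by
$$\nabla\Theta=-\omega x,\qquad\nabla\psi=\Omega x.$$
Note that $\omega>0$ in $B_1$.

**Proposition 3.** There is an integer $S$ such that, for each sequence $(A_m)$, there are $\mu_*,C$ with the following property. Let $L\ge1$ and $|\mu|\ge\max(\mu_*,L^{10})$, and let $I$ be a compact interval of length at most $L$. Let $h\in C^\infty(I\times\overline B_4)$ vanish near the initial time and satisfy

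$$\|\partial_t^kh(t)\|_{C^m}\le A_m\qquad(0\le k\le8,\ m\ge0). \tag{2.1}$$

Let $\theta$ be a smooth solution on $I$, supported in $B_3$ and initially equal to $\Theta$, of

$$\partial_t\theta+\{\mu\,g*\theta+h-x\cdot\langle\theta,\nabla h\rangle,\ \theta\}=0. \tag{2.2}$$

Then $\operatorname{supp}\theta\subset B_2$, $\|\theta-\Theta\|_{H^3}\le C/|\mu|$, and

$$|\partial_t^k\langle\theta,f\rangle|\le CL\|f\|_{C^S(B_3)}\qquad(0\le k\le8). \tag{2.3}$$

By a reflection we may assume $\mu>0$. The solution is a rearrangement of $\Theta$, and $\langle\theta,x\rangle=0$ by (1.2). Constants in this section depend only on $\alpha$ and $(A_m)$.

### 2.1. Coercivity

Call a function *mean-free* if its averages over circles centred at $0$ vanish. Put
$$\mathcal A\xi=\Omega\xi+g*(\omega\xi).$$

**Lemma 4.** We have $\Omega>0$, and:

(a) For mean-free $\xi\in L^2(\omega\,dx)$, $\langle\omega\xi,\mathcal A\xi\rangle\ge0$. Equality holds only if $\xi$ is linear on $B_1$.

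(b) The map $(\xi,a)\mapsto(\mathcal A\xi-a\cdot x,\ \langle\omega\xi,x\rangle)$ is an automorphism of $\{\xi\in C^\infty(\overline B_3)\text{ mean-free}\}\times\mathbb R^2$.

*Proof.* On the angular modes $\pm m$, $m\ge1$, convolution with $-g$ has the following kernel with respect to $s\,ds$ (integrate by parts in the angle, as in [CFMS]):
$$G_m(r,s)=\frac{rs}{m}\int_{-\pi}^{\pi}\frac{\sin\phi\,\sin m\phi}{|r-se^{i\phi}|^{2+\alpha}}\,d\phi.$$
For $m\ge2$ we have $|\sin m\phi|<m|\sin\phi|$ a.e., so $|G_m|<G_1$ a.e.

Differentiating $\psi=g*\Theta$ gives $\mathcal Ax_1=\mathcal Ax_2=0$, that is, $r\Omega(r)=\int G_1(r,s)\omega(s)s^2ds$. Since $G_1\gtrsim rs$ on bounded sets, $\Omega>0$.

If the $m$-th mode of $\xi$ is $r\eta(r)e^{im\phi}$, its contribution to $\langle\omega\xi,\mathcal A\xi\rangle$ is
$$2\pi\iint\Big[G_1\frac{|\eta(r)|^2+|\eta(s)|^2}{2}-G_{|m|}\operatorname{Re}\big(\eta(r)\overline{\eta(s)}\big)\Big]\omega(r)\omega(s)r^2s^2\,dr\,ds.$$
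This proves (a).

On mean-free $H^k(B_3)$ functions times $\mathbb R^2$, the map in (b) is a compact perturbation of $(\xi,a)\mapsto(\Omega\xi,a)$. It therefore suffices to prove injectivity. If $\mathcal A\xi=a\cdot x$, pairing with $\omega x$ gives $a=0$. Then (a) and $\langle\omega\xi,x\rangle=0$ give $\omega\xi=0$. Hence $\Omega\xi=0$. ∎

**Lemma 5.** Let $\Theta+R$ be a rearrangement of $\Theta$ supported in $B_2$, and put $\Pi=\langle\psi,R\rangle$. Then

$$\|R\|^2\lesssim\Pi,\qquad|\langle f,R\rangle|\lesssim\|f\|_{C^2(B_2)}\Pi\quad\text{for smooth radial }f. \tag{2.4}$$

If $\|R\|$ is small enough, then also

$$\Pi\lesssim\Pi+\tfrac12\langle R,g*R\rangle+C|\langle R,x\rangle|^2. \tag{2.5}$$

*Proof.* By the Hardy–Littlewood inequality, $\langle f,R\rangle\ge0$ for radial nondecreasing $f$. Applying this to $C\|f\|_{C^2}\psi\pm f$ gives the second bound in (2.4).

Choose a convex $Q\in C^2(\mathbb R)$, with $Q''$ bounded, such that $Q'(\psi)=-\Theta$ on $B_2$. Then $Q''(\psi)=\omega/\Omega$. The function $Q^*(a)=\sup_s(-sa-Q(s))$ is bounded on the range of $\Theta$. For any $\zeta$,
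$$Q^*(\Theta+R)\ge-(\psi-\zeta)(\Theta+R)-Q(\psi-\zeta),\qquad Q^*(\Theta)=-\psi\Theta-Q(\psi).$$
The left sides have the same integral over $B_2$. Therefore

$$\langle\zeta,R\rangle\le\Pi+\int_{B_2}\big[Q(\psi-\zeta)-Q(\psi)+\zeta Q'(\psi)\big]. \tag{2.6}$$

The integral is at most $C\|\zeta\|^2$. Taking $\zeta$ to be a small multiple of $R$ gives $\|R\|^2\lesssim\Pi$.

If (2.5) fails, there are $R_j\to0$ in $L^2$ with
$$\Pi_j+\tfrac12\langle R_j,g*R_j\rangle+j|\langle R_j,x\rangle|^2<\Pi_j/j.$$
Then $0<\Pi_j\to0$. By (2.4), a subsequence of $R_j/\sqrt{\Pi_j}$ converges weakly to a mean-free $f$. Convolution with $g$ is compact on $L^2(B_2)$, so $\langle f,g*f\rangle\le-2$ and $\langle f,x\rangle=0$.

Use $\sqrt{\Pi_j}\,\zeta$ in (2.6), with $\zeta$ continuous. In the limit,
$$\langle\zeta,f\rangle\le1+\tfrac12\int(\omega/\Omega)\zeta^2.$$
By the Riesz representation theorem, $f=\omega\xi$ with $\int\omega\Omega\xi^2\le2$. Thus $\langle\omega\xi,\mathcal A\xi\rangle\le0$. Lemma 4(a) and $\langle f,x\rangle=0$ force $f=0$, a contradiction. ∎

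### 2.2. Coordinates in which the flow is almost circular

For an area-preserving diffeomorphism $\Phi$, put
$$g_\Phi f=\big(g*(f\circ\Phi^{-1})\big)\circ\Phi.$$
This operator has kernel $g(\Phi(x)-\Phi(y))$. If $\partial_t\Phi=D\Phi\,\nabla^\perp q$, the chain rule gives

$$\partial_t\theta+\{F,\theta\}=0\iff\partial_t(\theta\circ\Phi)+\{F\circ\Phi-q,\ \theta\circ\Phi\}=0. \tag{2.7}$$

**Lemma 6.** Under (2.1) there are such $\Phi,q$, with $\Phi=\mathrm{id}$ outside $B_3$, and smooth functions $\Psi_1,\rho$, with $\Psi_1$ radial, such that on $B_2$

$$\mu g_\Phi\Theta+h\circ\Phi-\Phi\cdot\langle\Theta,(\nabla h)\circ\Phi\rangle-q=\Psi+\rho,\qquad\Psi=\mu\psi+\Psi_1. \tag{2.8}$$

Moreover:

- The quantities $\mu(\Phi-\mathrm{id})$, $\Psi_1$ and $\mu^9\langle\Theta,\Phi\rangle$, their first time derivatives, and $\mu^8\rho$ are bounded in every spatial $C^m$ norm.
- $\Phi(t)$ depends only on $\partial_t^kh(t)$ for $k\le7$, and is the identity when these vanish.
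- If (2.1) holds at some time for all $k$, then each higher time derivative of these quantities is also bounded at that time.

*Proof.* Put $\sigma=1/\mu$ and $\chi=\sum_{j=1}^8\sigma^j\chi_j$, with $\chi_j(t)\in C_c^\infty(B_3)$ to be chosen. For fixed $t$, let $\Phi^s$ be the flow of $\nabla^\perp\chi(t)$, and let $\Phi=\Phi^1$. Then we may take $q=\int_0^1(\partial_t\chi)\circ\Phi^s\,ds$.

With $a=\sum_{j=1}^8\sigma^{j-1}a_j(t)\in\mathbb R^2$, set
$$F=\sigma^{-1}(g_\Phi\Theta-\psi)+h\circ\Phi+a\cdot\Phi-q.$$
This is a smooth function of $\sigma\in[0,1]$ with values in $C^\infty(\overline B_3)$. To first order in $\chi$,
$$\Theta\circ\Phi^{-1}=\Theta-\omega\partial_\phi\chi,\qquad\psi\circ\Phi=\psi-\Omega\partial_\phi\chi.$$
Hence the coefficients of $\sigma^{j-1}$ in $F$ and of $\sigma^j$ in $\langle\Theta,\Phi\rangle$ are
$$-\mathcal A\partial_\phi\chi_j+a_j\cdot x+F_j\qquad\text{and}\qquad-\langle\omega\partial_\phi\chi_j,x\rangle+m_j.$$
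Here $F_j$ and $m_j$ are continuous polynomial expressions in $h$ and in $\chi_l,\partial_t\chi_l,a_l$ for $l<j$.

Lemma 4(b) gives $\xi=\partial_\phi\chi_j$ and $a_j$ that make the first coefficient radial and the second zero. Take
$$\chi_j(x)=\frac1{2\pi}\int_0^{2\pi}\phi\,\xi(e^{i\phi}x)\,d\phi,$$
multiplied by a fixed cutoff equal to $1$ on $B_2$. Inductively, $\chi_j$ and $a_j$ depend only on $\partial_t^kh$ for $k\le j-1$.

Taylor's theorem now gives $F=\Psi_1+\rho_0$ on $B_2$, with $\Psi_1$ radial and $\rho_0=O(\sigma^8)$. It also gives $\langle\Theta,\Phi\rangle=O(\sigma^9)$ and the stated bounds on time derivatives.

It remains to identify $a$. By (2.7), $\Theta\circ\Phi^{-1}$ is transported with stream function
$$\mu\,g*(\Theta\circ\Phi^{-1})+h+a\cdot x-\rho_0\circ\Phi^{-1}.$$
Its first moment is $\langle\Theta,\Phi\rangle$. Differentiating this moment and using (1.2) gives
$$a+\langle\Theta,(\nabla h)\circ\Phi\rangle=O(\sigma^8).$$
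In the setting of the last bullet, the same holds for the time derivatives of this expression. Absorbing it into $\rho_0$ proves (2.8). ∎

### 2.3. Proof of Proposition 3

Write $\vartheta=\theta\circ\Phi=\Theta+R$, so that $R=0$ initially. Put
$$H=\Psi+\mu g_\Phi R,\qquad c=-\langle R,(\nabla h)\circ\Phi\rangle.$$
By (2.7) and (2.8),

$$\partial_t\vartheta+\{H+c\cdot\Phi+\rho,\ \vartheta\}=0. \tag{2.9}$$

Set $\nu=\mu L$ and $\delta=L\mu^{-8}$. A *word* $D=\partial_{i_1}\cdots\partial_{i_k}\partial_\phi^j$ has length $|D|=j+k$ and weight $[D]=\nu^{j+2k}$. Define
$$\|f\|_m^2=\sum_{|D|\le m}[D]^{-2}\|Df\|^2.$$
We argue by continuity, assuming

$$\operatorname{supp}\vartheta\subset\overline B_{3/2},\qquad\|R\|_{10}\le\mu^{1/10}\delta. \tag{2.10}$$

**Step 1: the $L^2$ bound.** Let
$$E=\mu^{-1}\langle\Psi,R\rangle+\tfrac12\langle R,g_\Phi R\rangle.$$
The kernels of $g_\Phi-g_{\mathrm{id}}$ and $\partial_tg_\Phi$ are $O(\mu^{-1}|x-y|^{-\alpha})$. Also $\langle\vartheta,\Phi\rangle=0$, so $|\langle R,x\rangle|\lesssim\mu^{-1}\|R\|+\mu^{-9}$. Lemma 5 therefore gives, for large $\mu$,

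$$\Pi\le CE+C\mu^{-18}. \tag{2.11}$$

From (2.9),
$$\mu E'=\langle\partial_t\Psi_1,R\rangle+\tfrac\mu2\langle R,(\partial_tg_\Phi)R\rangle-\langle H,\{\rho,\vartheta\}\rangle-\langle H,\{c\cdot\Phi,\vartheta\}\rangle.$$
The first two terms are $O(\Pi)$ by (2.4). The third is $O(\mu^{-7}\|R\|)$. Indeed, $\langle\Psi,\{f,\Theta\}\rangle=0$ for every $f$, and $\|\nabla g_\Phi R\|_{L^2(B_2)}\lesssim\|R\|$.

For the fourth term, write $H=\mu g_\Phi\vartheta+P$, where $P=\Psi-\mu g_\Phi\Theta$ is bounded in $C^1(B_2)$. By (1.2), $\langle g_\Phi f,\{c\cdot\Phi,f\}\rangle=0$ for both $f=\vartheta$ and $f=\Theta$. Thus
$$\langle H,\{c\cdot\Phi,\vartheta\}\rangle=\langle P,\{c\cdot\Phi,R\}\rangle=O(\|R\|^2).$$

We have shown $E'\lesssim\mu^{-1}\Pi+\mu^{-8}\sqrt\Pi$. Since $L/\mu$ is small, integration and (2.11) give

$$\|R\|\lesssim\delta. \tag{2.12}$$

**Step 2: higher derivatives.** Take a cutoff $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and put
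$$\mathcal Gf=\zeta\big(g_\Phi(\zeta f)-\mu^{-1}\Phi\cdot\langle\zeta f,(\nabla h)\circ\Phi\rangle\big),\qquad\mathcal B=\omega\partial_\phi\mathcal G.$$

We use the standard pseudodifferential calculus [H, §18.1]. Order is invariant under diffeomorphisms, a commutator has order one less than the product, and operators of order $0$ are bounded on $L^2$. All of this is uniform over bounded families.

Thus $\mathcal G$ is a bounded family of order $\alpha-2\le-1$, symmetric up to a smoothing operator. Since $\omega\partial_\phi$ is skew-adjoint, $\mathcal B$ has order $0$ and $\mathcal B+\mathcal B^*$ has order $-1$. With the smooth radial function $\widetilde\Omega=\partial_r\Psi/(\mu r)$, equation (2.9) reads

$$\partial_tR+\mu\widetilde\Omega\partial_\phi R+\mu\mathcal BR+\{\mu\mathcal GR+\rho,R\}+\{\rho,\Theta\}=0. \tag{2.13}$$

The commutator of a word $D$ with a compactly supported operator of order $0$ is a sum of order $0$ operators applied to proper subwords of $D$. These subwords have weight at most $[D]/\nu$. In particular, such operators are bounded for $\|\cdot\|_m$, uniformly in $\nu$. The relations $[\partial_\phi,\partial_1]=-\partial_2$, $[\partial_\phi,\partial_2]=\partial_1$ and the embedding $H^2\subset L^\infty$ give

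$$\begin{gathered}\|\partial_\phi f\|_{m-1}\lesssim\nu\|f\|_m,\qquad\|\nabla f\|_{m-1}\lesssim\nu^2\|f\|_m,\\ \|Df\|_{L^\infty}\lesssim\nu^4[D]\|f\|_{|D|+2},\qquad\|ff'\|_m\lesssim\nu^4\|f\|_m\|f'\|_m\quad(m\ge3).\end{gathered} \tag{2.14}$$

Apply $D$ to (2.13), pair with $[D]^{-2}DR$, and sum over $1\le|D|\le10$. There are four contributions.

- *Rotation.* For $f=\partial_\phi^jR$, rotation invariance gives $\nabla^kf:\nabla^k\partial_\phi f=\frac12\partial_\phi|\nabla^kf|^2$. This integrates to zero against $\widetilde\Omega$. Every other term trades at least one Cartesian derivative for one $\partial_\phi$. The total is $O(\mu\nu^{-1}\|R\|_{10}^2)$.
- *The term $\mu\mathcal BR$.* The commutator $[D,\mathcal B]$ gains a factor $\nu^{-1}$. So does $\langle DR,\mathcal BDR\rangle$, because $\mathcal B+\mathcal B^*$ absorbs the first letter of $D$. The total is again $O(\mu\nu^{-1}\|R\|_{10}^2)$.
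- *Transport by $b=\nabla^\perp(\mu\mathcal GR+\rho)$.* The term $b\cdot\nabla DR$ integrates to zero. Each remaining product has at most $10$ derivatives on each of $b$ and $R$, and at most $11$ in all. Put the factor with fewer derivatives in $L^\infty$. By (2.14), the total is $O(\nu^6(\mu\|R\|_{10}+\mu^{-8})\|R\|_{10}^2)$. By (2.10), the prefactor is $O(L^7\mu^{-9/10})=O(1/L)$.
- *The source.* It contributes $O(\mu^{-8}\|R\|_{10})$.

Together with (2.12), this shows that $X=\|R\|_{10}^2-\|R\|^2$ satisfies $X'\lesssim(X+\delta^2)/L$. Hence

$$\|R\|_{10}\lesssim\delta. \tag{2.15}$$

The radial velocity in (2.9) is then $O(\mu\nu^4\delta)$, so the radius of the support grows by $O(L^6\mu^{-3})$. Both assumptions in (2.10) improve, and they therefore hold on all of $I$. It follows that $\operatorname{supp}\theta\subset B_2$ and
$$\|\theta-\Theta\|_{H^3}\lesssim\mu^{-1}+\nu^6\delta\lesssim\mu^{-1}.$$

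**Step 3: time derivatives.** Fix $t_*\in I$. By (2.2), the derivatives $\partial_t^k\theta(t_*)$ with $k\le8$ are determined by $\theta(t_*)$ and by $\partial_t^lh(t_*)$ with $l\le7$. The latter also determine $\Phi(t_*)$.

We may therefore replace $h$ by its Taylor polynomial of degree $7$ at $t_*$, and $\theta$ by the local solution with the same value at $t_*$. This leaves $R(t_*)$ unchanged, and the last assertion of Lemma 6 applies. Time derivatives of $g_\Phi$ are given by commutators of $g*$ with smooth vector fields, so those of $\mathcal G$ are bounded of order $-1$. All estimates below are at time $t_*$.

Write (2.13) as
$$\partial_tR=\mu\mathcal LR+\mu\{R,\mathcal GR\}-\{\rho,\Theta\},\qquad\mathcal L=-\widetilde\Omega\partial_\phi-\mathcal B-\mu^{-1}\{\rho,\cdot\}.$$
As maps from $\|\cdot\|_m$ to $\|\cdot\|_{m-1}$ with $4\le m\le10$, the operator $\mathcal L$ has norm $O(\nu)$, and the bilinear bracket has norm $O(\nu^6)$. The same holds for their time derivatives. Since $\nu^6\delta\le1$, induction from (2.15) gives

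$$\|\partial_t^kR\|_{10-k}\lesssim(\mu\nu)^k\delta\qquad(k\le7). \tag{2.16}$$

For a smooth function $f_0(t,x)$, put $f_1=\mathcal L^*f_0+\mu^{-1}\partial_tf_0$. Then
$$\partial_t\langle R,f_0\rangle=\mu\langle R,f_1\rangle+\mu\langle R,\{\mathcal GR,f_0\}\rangle-\langle\{\rho,\Theta\},f_0\rangle.$$
Passing from $f_0$ to $f_1$ costs one derivative and no power of $\mu$. The quadratic form in the middle is bounded on $L^2$. By (2.16), its $l$-th time derivative is $O((\mu\nu)^l\delta^2)$ for $l\le7$.

Iterating the identity gives, for $k\le8$,
$$|\partial_t^k\langle R,f_0\rangle|\lesssim\mu^8\delta+\mu^8\nu^7\delta^2=L+L^9/\mu\lesssim L.$$
The implied constant is proportional to a $C^S$ norm of $f_0$, for an absolute integer $S$. Since $\langle\theta,f\rangle=\langle\Theta+R,f\circ\Phi\rangle$, this proves (2.3). ∎

## 3. The shear produced by a passing dipole

Point vortices of strengths $\pm1$ at $(0,\pm\frac12)$ travel with velocity $(1,0)$. In their frame, the velocity field is $W=\nabla^\perp\mathcal H$, where
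$$\mathcal H(x,y)=y+\varphi(x,y),\qquad\varphi(x,y)=g(x,y-\tfrac12)-g(x,y+\tfrac12).$$
Far from the origin, $|\nabla^k\varphi|\lesssim|(x,y)|^{-1-\alpha-k}$. For large $b$, the streamline $\mathcal H=b$ is therefore a graph $y=y(x,b)$ with $|y-b|\le1$. Define
$$\kappa(b)=\int_{\mathbb R}y_{bb}(x,b)\,dx.$$

**Lemma 7.** The function $\kappa$ tends to $0$ at infinity and is nonzero for all large $b$.

*Proof.* Expanding $y=b-\varphi(x,y)$ gives
$$y_{bb}=-\varphi_{yy}+\tfrac12(\varphi^2)_{yyy}+O(|(x,b)|^{-7}),$$
with the right side evaluated at $(x,b)$. Also $\varphi=-g_y+O(|(x,y)|^{-3-\alpha})$, and this expansion may be differentiated.

If $\alpha>0$, then $\int g_y(x,b)\,dx=c_\alpha b^{-\alpha}$ with $c_\alpha>0$. Hence $\kappa(b)\sim\alpha(\alpha+1)c_\alpha b^{-2-\alpha}$.

If $\alpha=0$, then $\int\varphi_{yy}\,dx=-\int\varphi_{xx}\,dx=0$, while $\int g_y^2\,dx=\pi/(2b)$. Hence $\kappa(b)\sim-\frac{3\pi}{2}b^{-4}$. ∎

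Given a large $b_*$, we can thus fix $2b_*\le b_1<b_2$ such that the numbers $\beta_k=\kappa(b_k)/\sqrt2$ are distinct and lie in $[-1,1]$. Put $\bar\beta=(\beta_1+\beta_2)/2$.

## 4. Finite systems of dipoles

### 4.1. Scales

We choose constants in this order: $M\ge100$, then $b_*$, then $b_1,b_2$, and finally a large integer $n_0$. Define
$$\ell_n=(n!)^{-3},\qquad\lambda_n=n^{150},\qquad v_n=\lambda_n\ell_n,\qquad\Gamma_n=\lambda_n\ell_n^{2+\alpha}.$$
These are the width, frequency, speed and strength of dipole $n$. Its two cores have radius and frequency
$$r_n=n^{-M}\ell_n,\qquad\mu_n=\Gamma_nr_n^{-2-\alpha}=n^{150+(2+\alpha)M}.$$
Also put
$$\gamma_n=\frac{\Gamma_{n+1}\ell_{n+1}}{\Gamma_n\ell_n},\qquad t_n=n^{-30},\qquad\tau_n=\frac{\gamma_nt_n}{n^2},\qquad I_n=[t_n-\tau_n,t_n+\tau_n],$$
and $T=t_{n_0}+\tau_{n_0}$. The windows $I_n$, $n\ge n_0$, are disjoint. We have

$$\frac{v_{n+1}}{v_n}\asymp n^{-3},\quad\gamma_n\asymp n^{-9-3\alpha},\quad t_n-t_{n+1}\asymp\frac{t_n}{n},\quad\tau_n\gtrsim n^{-44},\quad t_n^2\lesssim\gamma_n\tau_n. \tag{4.1}$$

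We often use $\sum_{m\ge n}m^C\ell_m\lesssim_Cn^C\ell_n$.

Choose unit vectors with $e_{n+1}=(e_n+e_n^\perp)/\sqrt2$. The intended meeting point of dipoles $n$ and $n+1$ is

$$p_n=\sum_{m\ge n}v_{m+1}(t_m-t_{m+1})\big(e_{m+1}+\bar\beta\gamma_{m+1}e_{m+1}^\perp\big). \tag{4.2}$$

### 4.2. The auxiliary system

Fix $J>n_0$. A *vortex* is an index $i=(n,\pm)$ with *level* $n\in[n_0,J]$. Put $\Gamma_i=\pm\Gamma_n$, $\mu_i=\pm\mu_n$ and $r_i=r_n$. The vortex has a centre $z_i(t)$ and a profile $\theta_i(t,y)$, and it represents the scalar

$$\theta^i(t,x)=\mu_ir_i^\alpha\,\theta_i\big(t,(x-z_i)/r_i\big). \tag{4.3}$$

Write
$$z_{n,\pm}=x_n\pm\tfrac12\ell_nD_n,\qquad w_n=x_{n+1}-x_n.$$
A configuration is *admissible* if $\ell_n/2\le|z_i-z_j|\le v_n$ for all $i\ne j$, where $n$ is the lower of their two levels. Define
$$u_j(t,x)=\Gamma_j\int K(x-r_jy)\theta_j(t,y)\,dy,\qquad U_i(t,x)=\sum_{j\ne i}u_j(t,x-z_j),$$
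$$V_i=\int U_i(t,z_i+r_iy)\theta_i(t,y)\,dy,\qquad\overline V_n=\tfrac12(V_{n,+}+V_{n,-}).$$
Define $h_i$ on $\overline B_4$ by $h_i(t,0)=0$ and
$$\nabla^\perp h_i(t,y)=r_i^{-1}\big(U_i(t,z_i+r_iy)-U_i(t,z_i)\big).$$

Let $\eta_n(t)=\eta(n^{400}t)$, where $\eta$ is smooth, equals $0$ on $(-\infty,-1]$, and equals $1$ on $[0,\infty)$. Let $\eta_*\ge0$ be a fixed bump function rescaled to have support in $I_J$ and integral $1$. For a parameter $\beta\in[-1,1]$, consider

$$\begin{gathered}x_{n_0}'=\eta_{n_0}\overline V_{n_0},\qquad w_n'=\eta_n(\overline V_{n+1}-\overline V_n),\\ D_n'=\eta_n\ell_n^{-1}(V_{n,+}-V_{n,-})-\mathbf 1_{n=J}\,\beta\gamma_J\eta_*e_J,\\ \partial_t\theta_i+\{\mu_ig*\theta_i+\eta_n(h_i-y\cdot\langle\theta_i,\nabla h_i\rangle),\ \theta_i\}=0.\end{gathered} \tag{4.4}$$

The data, imposed at time $-T$, are
$$x_n=p_n-v_nt_ne_n,\qquad D_n=e_n^\perp,\qquad\theta_i=\Theta.$$

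Negative times serve only to prepare the cores. Two features of the system matter:

- The state at time $0$ does not depend on $\beta$.
- For $t\ge0$, each $\theta^i$ of level less than $J$ is transported exactly by $K*\sum_j\theta^j$.

For fixed $J$, this is a finite system of $\alpha$-SQG equations and ODEs. Near admissible configurations, the coupling fields are smooth in $y$ and depend smoothly on the centres and on the profiles in $L^2(B_3)$. The usual $H^m$ energy method, with an $L^2$ estimate for differences, gives a unique smooth local solution that depends continuously on $\beta$. It can be continued as long as the configuration is admissible and the profiles are supported in $B_2$ and bounded in $H^3$.

From now on, implied constants do not depend on $n,n_0,J,\beta$ or $b_*$.

**Proposition 8.** There are $M$ and $N$ such that, for large $n_0$ and as long as the configuration has been admissible, every vortex of level $n$ satisfies
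$$\operatorname{supp}\theta_i\subset B_2,\qquad\|\theta_i\|_{H^3}\lesssim1,\qquad\|h_i\|_{C^m}\lesssim_mn^N.$$

*Proof.* We argue by continuity. Assume that all profiles are supported in $B_3$ and that, at every level $n$,

$$|\partial_t^k\langle\theta_i,f\rangle|\le n^M\|f\|_{C^S(B_3)}\qquad(1\le k\le8). \tag{4.5}$$

This holds near time $-T$. Until the last paragraph of the proof, all constants and exponents are independent of $M$.

Since $\int\theta_j=1$, we may subtract a constant from $f$ in (4.5). For $f(y)=\nabla^lK(x-r_my)$, this gains a factor $r_m/|x|$, which cancels $m^M$ when $|x|\gtrsim\ell_m$. Thus, for $j$ of level $m$,

$$|\partial_t^k\nabla^lu_j(t,x)|\lesssim_l\Gamma_m|x|^{-1-\alpha-l}\qquad(k\le8,\ |x|\ge\ell_m/8). \tag{4.6}$$

For quantities attached to level $n$, write $f\preceq_ka$ if $|\partial_t^lf|\le Cn^Ca$ for all $l\le k$. We prove by induction on $k\le8$ that

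$$w_n\preceq_k\ell_n,\qquad\ell_nD_n\preceq_k\ell_n. \tag{4.7}$$

For $k=0$ this follows from admissibility. Assume it for $k$. By summation, $z_i-z_j\preceq_k\ell_n$ when $n$ is the lower level of $i,j$.

For $i$ of level $n$, write
$$\nabla^\perp h_i(y)=\sum_{j\ne i}\int_0^1\nabla u_j(z_i-z_j+sr_iy)\,y\,ds.$$
By (4.6) and the chain rule, a term of level $m$ is $\preceq_k\lambda_m$ if $m\le n$, and $\preceq_kv_m/\ell_n$ if $m>n$. Derivatives in $y$ do not worsen these bounds. Summing gives

$$\nabla^lh_i\preceq_k1\quad\text{for every }l, \tag{4.8}$$

with an exponent independent of $l$. By (4.5), it follows that
$$V_i-U_i(z_i)=r_n\langle\nabla^\perp h_i,\theta_i\rangle\preceq_k\ell_n.$$

Now let $i,i'$ have levels in $\{n,n+1\}$, and consider $U_i(z_i)-U_{i'}(z_{i'})$. A vortex $j$ of level $m\ge n$ contributes terms that are $\preceq_kv_m$. If $m<n$, cut $u_j$ off smoothly so that it vanishes on $B_{\ell_m/8}$ and is unchanged outside $B_{\ell_m/4}$. Calling the result $\tilde u_j$, the contribution is
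$$\int_0^1\nabla\tilde u_j\big(z_{i'}-z_j+s(z_i-z_{i'})\big)(z_i-z_{i'})\,ds\preceq_k\lambda_m\ell_n.$$
Summing gives $V_i-V_{i'}\preceq_k\ell_n$. The derivatives of $\eta_n$ and $\eta_*$ are polynomially bounded in $n$ and $J$ respectively. So (4.4) gives (4.7) for $k+1$.

By (4.8) with $k=8$, there are $N\ge1$ and $(A_m)$, independent of $M$, such that
$$\|\partial_t^k(\eta_nh_i)\|_{C^m}\le A_mn^N\qquad(k\le8).$$

Choose $M=\max(100,10N)$. In the time variable $n^Nt$, Proposition 3 applies with $L=n^N$, $h=n^{-N}\eta_nh_i$ and $\mu=n^{-N}\mu_i$. It gives the support and $H^3$ bounds. It also gives (4.5) with $Cn^{9N}$ in place of $n^M$. For large $n_0$ this is a strict improvement. ∎

The same decomposition of $V_i-V_{i'}$, without time derivatives, gives $|w_n'|+\ell_n|D_n'|\lesssim n^{151}v_n$ for $t\le0$. These variables move only for a time $n^{-400}$ before $t=0$. Hence the configuration is admissible on $[-T,0]$, and

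$$|w_n(0)-w_n(-T)|+\ell_n|D_n(0)-e_n^\perp|\lesssim n^{-99}\ell_n. \tag{4.9}$$

## 5. The cascade

Put $\mathcal U_n=-K(D_n)$, so that an isolated point dipole would move with velocity $v_n\mathcal U_n$. For a unit vector $e$,

$$-K(e^\perp-se)=e+se^\perp+O(s^2). \tag{5.1}$$

Call the solution *regular on* $[0,t_*]\subset[0,T]$ if it exists there and the following hold for all relevant indices:

- **(R1)** $|D_n-e_n^\perp|\le1/100$ and $|w_n|\le T^{1/2}v_n$.
- **(R2)** $|x_m-x_n|\ge n^{100}\ell_n$ for $m>n$, unless $m=n+1$ and $t\in I_n$.
- **(R3)** $|w_n|\ge b_*\ell_n$.

These conditions hold strictly at $t=0$. They imply admissibility with room to spare, so Proposition 8 applies.

### 5.1. Motion between encounters

Let $c_n=\mathbf 1_{I_n}\ell_n/|w_n|$ for $n_0\le n<J$, and $c_n=0$ otherwise. We first show that a regular solution satisfies

$$w_n'=v_{n+1}\mathcal U_{n+1}-v_n\mathcal U_n+O\Big(|w_n|+n^{-97}v_n+\sum_{|m-n|\le1}v_mc_m\Big), \tag{5.2}$$

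and

$$\begin{aligned}&D_n'=O(1)&&\text{outside }I_n\cup I_{n-1},\\&D_{n+1}'=O(1+\lambda_nc_n^2),\quad(D_n+\gamma_nD_{n+1})'=O(1)&&\text{on }I_n,\ n<J,\\&D_J'=-\beta\gamma_J\eta_*e_J+O(1)&&\text{on }I_J.\end{aligned} \tag{5.3}$$

Outside a disc of radius $d\ge\ell_m/4$ about its centre, a vortex of level $m$ generates a field of size $O(v_m\ell_m/d)$. The Lipschitz constant of this field there is $O(\lambda_m\ell_m^2/d^2)$.

Hence the levels separated from level $n$ as in (R2) have total Lipschitz constant $O(\sum_mm^{-50})=O(1)$ on its cores. The same bound holds for the levels $m\le n-2$ on the union of the cores of levels $n$ and $n+1$. This gives the term $O(|w_n|)$ in (5.2). The other interactions between different levels in (5.2) are bounded by their size.

Since $K$ is odd, the two cores of one dipole give each other exactly the same mean velocity, namely $v_n(\mathcal U_n+O(n^{-M}))$. Their interaction therefore does not affect $D_n$. For the same reason, interactions among the four vortices of levels $n$ and $n+1$ do not affect
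$$\sum\Gamma_iz_i=\Gamma_n\ell_n(D_n+\gamma_nD_{n+1}).$$
This proves (5.2) and (5.3).

Take $b_*$, and then $n_0$, large. By (5.2),

$$w_n'\cdot e_n\le-v_n/2\quad\text{on }I_n. \tag{5.4}$$

Using $w_n\cdot e_n$ as the variable of integration, we get

$$\int v_nc_n\,dt\lesssim\ell_n\log n,\qquad\int\lambda_nc_n^2\,dt\lesssim\frac1{b_*},\qquad\int_{|w_n\cdot e_n|\ge n\ell_n}\lambda_nc_n^2\,dt\lesssim\frac1n. \tag{5.5}$$

With (4.9) and (5.3), this gives

$$|D_n-e_n^\perp|+|\mathcal U_n-e_n|\lesssim\begin{cases}t_n,&t\le t_n-\tau_n,\\\gamma_n,&t\le t_{n-1}-\tau_{n-1},\\T+\gamma_n+1/b_*,&\text{always}.\end{cases} \tag{5.6}$$

We fix $b_*$ so that the left side is at most $1/200$ for large $n_0$.

Define the free-flight paths
$$Y_n(t)=p_n-v_nt_ne_n+v_n\int_0^t\mathcal U_n.$$
Integrating (5.2) first gives $|w_n|\lesssim v_n(t+t_n)$. Reinserting this bound in (5.2) and summing over levels gives

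$$x_m-x_n=Y_m-Y_n+O\big(v_n(t+t_n)^2\big)\qquad(m>n). \tag{5.7}$$

**Lemma 9.** A regular solution satisfies

$$|w_n+v_n(t-t_n)e_n|\le\tfrac1{20}v_n|t-t_n|+Cv_n\tau_n/n. \tag{5.8}$$

Regularity on $[0,t_*]$, with $t_*<T$, extends beyond $t_*$ unless $t_*\in I_n$ and $|w_n(t_*)|=b_*\ell_n$ for some $n<J$.

*Proof.* We have already improved (R1). By (5.6) and (4.1),
$$|Y_n-p_n-v_n(t-t_n)e_n|\le\tfrac1{100}v_n|t-t_n|+Cv_n\gamma_n\tau_n.$$
By (5.6) and (4.2),
$$|Y_{n+1}-p_n|\lesssim v_{n+1}(\gamma_nt_n+|t-t_n|),$$
$$|Y_m|\lesssim v_{n+2}(t_n+|t-t_n|)\qquad(m\ge n+2).$$
Also $(t+t_n)^2\lesssim t_n^2+T|t-t_n|$.

Inserting these bounds in (5.7) with $m=n+1$ proves (5.8). In particular, $|w_n|\ge v_n\tau_n/2\gtrsim n^{106}\ell_n$ whenever $|t-t_n|\ge\tau_n$.

For $m\ge n+2$, note that $|p_n|\asymp v_{n+1}t_n/n$. The same bounds give
$$|x_n-x_m-p_n-v_n(t-t_n)e_n|\le\tfrac1{20}\big(v_n|t-t_n|+|p_n|\big).$$
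The angle between $p_n$ and $e_n$ tends to $\pi/4$, so
$$|p_n+v_n(t-t_n)e_n|\ge\tfrac13\big(|p_n|+v_n|t-t_n|\big).$$
Thus $|x_n-x_m|\ge|p_n|/4\gtrsim n^{116}\ell_n$.

So (R2) also holds with room to spare. Only (R3), inside a window, can stop the continuation. ∎

### 5.2. One encounter

Suppose $n<J$ and the solution is regular up to the end of $I_{n+1}$. By Lemma 9 and (5.4), it remains regular up to a first time $\sigma_n$ in the interior of $I_n$ at which $w_n\cdot e_n=n\ell_n$. Define the *impact parameter*
$$b=w_n(\sigma_n)\cdot e_n^\perp/\ell_n.$$
The crossing is transversal, so $\sigma_n$ and $b$ depend continuously on $\beta$.

**Lemma 10.** If $b\in[b_1,b_2]$, the solution is regular up to the end of $I_n$, and
$$\mathcal U_n(t_n+\tau_n)=e_n+\gamma_n\frac{\kappa(b)}{\sqrt2}e_n^\perp+O(\gamma_n/n).$$

*Proof.* Use the frame $(e_n,e_n^\perp)$. Put $Z=w_n/\ell_n$ and $P=D_{n+1}$, and let a dot denote $\lambda_n^{-1}\partial_t$. While the solution is regular in $I_n$,

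$$\dot Z=W(Z)+O(n^{-3}),\qquad\dot P=\nabla W(Z)P+O(n^{-3}), \tag{5.9}$$

with $W$ as in Section 3. To see this, Taylor expand the field of dipole $n$ about $x_{n+1}$. The errors are:

- $O(n^{-3})$ from the width and speed of dipole $n+1$ and from its action on $x_n$;
- $O(\gamma_n)$ from $D_n-e_n^\perp$;
- $O(n^{-M})$ from the core radii;
- $O(t_n)$ from all other levels, as in (5.2) and (5.3).

At time $\sigma_n$ we have $Z=(n,b)$. By (5.3), (5.5) and (5.6), also $P=e_{n+1}^\perp+O(1/n)$. By (5.4), the passage through $|Z_1|\le n$ lasts at most $4n$ units of rescaled time.

For the system (5.9) without errors, $\mathcal H(Z)$ and $\nabla\mathcal H(Z)\cdot P$ are conserved. Hence, during the passage,
$$\mathcal H(Z)=b+O(1/n),\qquad\nabla\mathcal H(Z)\cdot P=\tfrac1{\sqrt2}+O(1/n).$$
In particular $Z_2\ge b-2>b_*$. By Lemma 9 and (5.4), regularity persists through $I_n$. By (5.8), the passage is completed inside $I_n$.

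Since $W_1(Z)=-1/y_b(Z_1,\mathcal H(Z))$, differentiating and using (5.9) gives
$$\lambda_n^{-1}\partial_t\big[y_b(Z_1,\mathcal H(Z))P_1\big]=-y_{bb}(Z_1,\mathcal H(Z))\,(\nabla\mathcal H\cdot P)\,\dot Z_1+O(n^{-3}).$$
Integrate from $Z_1=n$ to $Z_1=-n$. We have $|y_{bb}|+|y_{bbb}|\lesssim(|x|+b)^{-3}$. At both ends, $y_b=1+O(n^{-2})$ and $\nabla\mathcal H=(0,1)+O(n^{-2})$. Thus $P$ changes during the passage by
$$\frac{\kappa(b)}{\sqrt2}e_n+O(1/n).$$
By (5.5), the rest of $I_n$ contributes $O(1/n)$.

The bound on $(D_n+\gamma_nD_{n+1})'$ in (5.3) now gives
$$D_n(t_n+\tau_n)=e_n^\perp-\gamma_n\frac{\kappa(b)}{\sqrt2}e_n+O(\gamma_n/n).$$
Apply (5.1). ∎

### 5.3. Transmission through all scales

**Proposition 11.** For large $n_0$ and every $J>n_0$, there are compact parameter intervals $\Sigma_J\supset\dots\supset\Sigma_{n_0}$ with the following properties. For $\beta\in\Sigma_n$, the solution is regular on $[0,t_n+\tau_n]$. At the two endpoints of $\Sigma_n$, in some order,

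$$\mathcal U_n(t_n+\tau_n)=e_n+\gamma_n\beta_ke_n^\perp+O(\gamma_n/n),\qquad k=1,2. \tag{5.10}$$

*Proof.* Let $\Sigma_J$ have endpoints $\beta_1,\beta_2$. The claim for $n=J$ follows from Lemma 9, (5.3) and (5.1).

Given $\Sigma_{n+1}$, the impact parameter $b$ of the encounter in $I_n$ is continuous on $\Sigma_{n+1}$. We compute it at the endpoints.

Between $I_{n+1}$ and $I_n$, the vector $\mathcal U_{n+1}$ changes by $O(t_n)$. Both windows have length $O(\tau_n)$. Hence (5.10) at level $n+1$ and (4.2) give
$$Y_{n+1}(\sigma_n)=p_n+v_{n+1}(t_n-t_{n+1})\gamma_{n+1}(\beta_k-\bar\beta)e_{n+1}^\perp+O(v_{n+1}\tau_n).$$
By (5.6),
$$Y_n(\sigma_n)\cdot e_n^\perp=p_n\cdot e_n^\perp+O(v_n\gamma_n\tau_n).$$
Using (5.7) and (4.1), we obtain
$$b=\frac{v_{n+1}\tau_n}{\ell_n}\left[\frac{(t_n-t_{n+1})\gamma_{n+1}}{\sqrt2\,\tau_n}(\beta_k-\bar\beta)+O(1)\right].$$

The prefactor is $\gtrsim n^{103}$, and the coefficient of $\beta_k-\bar\beta$ is $\asymp n$. The two numbers $\beta_k-\bar\beta$ are fixed, nonzero, and of opposite sign. So for large $n_0$ we have $b<b_1$ at one endpoint and $b>b_2$ at the other.

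Choose a subinterval $\Sigma_n$ that $b$ maps onto $[b_1,b_2]$, with endpoints going to endpoints. Lemma 10 completes the induction. The constant in (5.10) comes from Lemma 10 at each step, so it does not accumulate. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Fix a large $n_0$, and let $\Xi$ be the middle third of the interval between $\beta_1$ and $\beta_2$. By Proposition 11 and continuity, for every $\xi\in\Xi$ and every $J$ there is a solution of (4.4), regular on $[0,T]$, with

$$\mathcal U_{n_0}(T)\cdot e_{n_0}^\perp=\gamma_{n_0}\xi. \tag{6.1}$$

**Bounds.** For fixed $i$, Proposition 8 and the standard estimate
$$\tfrac d{dt}\|\theta_i\|_{H^m}\lesssim_m\big(\mu_n\|\theta_i\|_{H^3}+\|h_i\|_{C^{m+1}}\big)\|\theta_i\|_{H^m}$$
bound $\theta_i$ and $\partial_t\theta_i$ in every $H^m$, uniformly in $J$. The centres are uniformly Lipschitz on $[0,T]$.

For $0<s<\alpha+2/p$, the $H^3$ functions supported in $B_2$ embed in the Besov space $B^s_{p,1}$. This space embeds in $L^p$ and in each usual version of $W^{s,p}$. By (4.3) and scaling, with $u^i=K*\theta^i$,

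$$\|\theta^i\|_{B^s_{p,1}}\lesssim\mu_nr_n^{\alpha+2/p-s},\qquad\|u^i\|_{L^\infty}\lesssim\mu_nr_n,\qquad\|\nabla u^i\|_{L^\infty}\lesssim\mu_n. \tag{6.2}$$

Since $\mu_n$ is a power of $n$ and $r_n\le(n!)^{-3}$, the first two bounds are summable in $n$.

**The limit.** The state at time $0$ does not depend on $\xi$. First choose a sequence $J\to\infty$ along which all centres and profiles converge at time $0$. This defines $\theta^\circ$.

Then, for each $\xi$, use the Arzelà–Ascoli theorem to extract a further subsequence along which they all converge on $[0,T]$. By (6.2), the sums $\sum\theta^i$ converge in $C([0,T];W^{s,p})$ for all the stated exponents, and the velocities converge uniformly.

In the limit, each $\theta^i$ is transported by $u=K*\theta$, where $\theta=\sum_i\theta^i$. Hence $\theta$ solves (1.1) without force, has datum $\theta^\circ$, and satisfies property 1. Each dipole has mean zero, so $\theta^\circ$ does too.

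**Distinctness.** The field $u$ is smooth in space near the two cores of level $n_0$. These cores are the images of the initial ones under the flow of $u$. So $\theta$ determines their centres of mass, and hence $\mathcal U_{n_0}(T)$. Identity (6.1) passes to the limit. Different values of $\xi$ therefore give different solutions.

**The remaining properties.** For $d=|x-y|\le\frac12$, (6.2) gives
$$|u(x)-u(y)|\lesssim\sum_n\mu_n\min(d,r_n)\lesssim d\,|\log d|^C.$$
When $\alpha=1$, the piece $\theta^i$ obeys the same two bounds as $u^i$. This proves property 2.

The cores are disjoint and accumulate only at the Lipschitz curve $z_\infty(t)=\lim_nx_n(t)$. This gives property 3.

Each core is transported classically by a divergence-free field, and the supports are disjoint. So $\theta$ is renormalized and equimeasurable with $\theta^\circ$. Finally, $\partial_t\theta\in L_t^\infty H^{-1}$ has compact support and $g*\theta\in C_tH^1_{\rm loc}$. Therefore
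$$\tfrac d{dt}\langle\theta,g*\theta\rangle=2\langle\theta,u\cdot\nabla(g*\theta)\rangle=0.$$
This proves property 4. ∎

### Proof of Theorem 2

After a translation, $\operatorname{supp}\theta_*$ avoids $B_3$. Add to (4.4) a background scalar solving
$$\partial_t\theta_{\rm b}+\Big(K*\theta_{\rm b}+\sum_ju_j(t,\cdot-z_j)\Big)\cdot\nabla\theta_{\rm b}=0,\qquad\theta_{\rm b}(-T)=\theta_*,$$
and add $K*\theta_{\rm b}$ to every $U_i$. Include in admissibility the conditions that the cores lie in $B_1$ and that $\operatorname{supp}\theta_{\rm b}$ avoids $B_2$.

Outside $B_2$, the total field of the vortices is $O(\sum_n\Gamma_n)$ in every $C^m$. Since $T\to0$ as $n_0\to\infty$, the local theory bounds $\theta_{\rm b}$ and $\partial_t\theta_{\rm b}$ in every $H^m$, uniformly in $J$ and in large $n_0$. All speeds are bounded, so the two added conditions hold with room to spare.

In the induction (4.7), we also carry the bounds
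$$z_i\preceq_k1,\qquad\|\partial_t^l\theta_{\rm b}\|_{H^m}\lesssim_m1\quad(l\le k).$$
Given these bounds, the field $K*\theta_{\rm b}$ on $B_1$ enters (4.8) and the estimate of $V_i-V_{i'}$ like a vortex of lower level with $\ell=\lambda=1$. The first bound propagates to $k+1$ by (4.4). The second propagates by differentiating the background equation, using (4.6) and $\sum_nn^C\Gamma_n<\infty$. Thus Proposition 8 still holds.

In Section 5, the background adds a field with Lipschitz constant $O(1)$, which (5.2), (5.3) and (5.9) already allow. The rest of the proof is unchanged. Finally,
$$\|\theta^\circ-\theta_*\|_{W^{s,p}}\lesssim T+\sum_{n\ge n_0}\mu_nr_n^{\alpha+2/p-s},$$
which tends to $0$ as $n_0\to\infty$. ∎
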